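\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem*{decoding}{Decoding lemma}
\newtheorem*{collision}{Collision lemma}
\newtheorem*{pinning}{Pinning lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbf P}
\newcommand{\EE}{\mathbf E}
\newcommand{\e}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\ab}{\overline a}

\begin{document}
\title{Splittings of random walks in random sceneries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Whenever Kalikow's $[T,T^{-1}]$ transformation is written as a direct product of two systems, one of them is Bernoulli. This answers a question of Austin, and holds for $\alpha$-stable random walks in Bernoulli sceneries ($1<\alpha\le2$). We also show that Pinsker's conjecture fails even up to extension: every aperiodic, ergodic, zero entropy system is the Pinsker factor of a random walk in random scenery with drift which is not a factor of any product of a K-automorphism and a zero entropy system. Both results rest on a bound for the complexity of the scenery given a corrupted record.
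\end{abstract}
\maketitle

\section*{Introduction}

The entropy of the scenery of a random walk in random scenery is an invariant of relative isomorphism \cite{Aa} and, for walks such as the simple one, of isomorphism \cite{Au1}. Here we use the scenery to decide how these transformations can be decomposed into independent parts.

A \emph{system} is an invertible, probability preserving transformation of a standard space. We identify factors with invariant $\sigma$-algebras and count the one-point system as Bernoulli. The ambient probability is denoted by $\PP$, and $c,C$ are positive constants which may change from line to line.

\subsection*{Splittings}
A \emph{splitting} of a system is an isomorphism with a direct product. By the weak Pinsker theorem \cite{Au2}, every ergodic system splits into a Bernoulli shift and a system of arbitrarily small entropy. So a K-automorphism can be indecomposable only modulo Bernoulli shifts. Austin asked \cite[Question 16.8]{Au2} whether there is a non-Bernoulli K-automorphism each of whose splittings has a Bernoulli side. We'll see that Kalikow's example \cite{Ka} is one.

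\subsection*{Pinsker's conjecture}
Call a system \emph{split} if it is the direct product of a K-automorphism and a zero entropy system. Pinsker \cite{Pi} conjectured that all ergodic systems are split, and Ornstein \cite{O1,O2} gave counterexamples.

The example in \cite{O1} is nevertheless a \emph{factor} of a split system (see \cite{GW}). This leaves room for a weak form of the conjecture: every ergodic process is a stationary function of a deterministic process and an independent, purely nondeterministic one. We disprove this, and know of no earlier counterexample. The closest work is \cite{Be}, which studies when compact and $[T,T^{-1}]$ extensions fail to embed in product extensions.

\subsection*{Random walk in random scenery}
Our \emph{sceneries} are Bernoulli shifts $(Y,\nu,\sigma)$, where $Y=\mathbb A^\Z$, $\mathbb A$ is finite and the largest probability of a letter is $p_*<1$.

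Let $(\Omega,\tau)$ be the shift of independent, identically distributed, $\Z$-valued \emph{jumps} $(\omega_t)_{t\in\Z}$. Define $S_t$ by $S_0=0$ and $S_{t+1}-S_t=\omega_t$. We call the jumps \emph{admissible} if either

$\bullet$ they are \emph{simple} ($\pm1$ with equal probabilities), and then $a(n):=\sqrt n$; or

$\bullet$ they are strongly aperiodic and, for some constants $a(n)$, $S_n/a(n)$ converges in distribution to a symmetric $\alpha$-stable law with $1<\alpha\le2$.

The \emph{random walk in random scenery} (RWRS) is the transformation of $\Omega\times Y$, with product measure, given by
\[
T(\omega,y):=(\tau\omega,\sigma^{\omega_0}y).
\]
It is a K-automorphism \cite{Me} and is not Bernoulli \cite{Ka,dHS}. With simple jumps it is the $[T,T^{-1}]$ transformation.

\subsection*{Drift}
Given a system $(Z,R)$ and $\varphi:Z\to\Z$, the RWRS with \emph{drift} $\varphi$ is
\[
T_\varphi(z,\omega,y):=(Rz,\tau\omega,\sigma^{\varphi(z)+\omega_0}y).
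\]
The walker's position at time $t$ is $P_t:=\Phi_t+S_t$, where $\Phi_0=0$ and $\Phi_{t+1}-\Phi_t=\varphi\circ R^t$.

For $Z$ aperiodic and ergodic and $0<\gamma<1$, we define a \emph{tent drift of exponent $\gamma$}. Let $N_1$ be a large even integer (depending on $\gamma$) and $N_{k+1}:=2^{N_k}$. For $N=N_k$, let $M=M_k$ be the odd integer in $[N^\gamma,N^\gamma+2)$ and set
\[
w_k(i):=2\lfloor M\|i/N\|\rfloor ,
\]
where $\|\cdot\|$ is the distance to $\Z$. Take a Rokhlin tower of height $N^4$ and measure at least $1-1/N$. Let $p_k(z)$ be the level of $z$ modulo $N$, with $p_k=0$ off the tower. Put
\begin{equation}\label{drift}\tag{$\clubsuit$}
\varphi_k:=w_k\circ p_k\circ R-w_k\circ p_k,\qquad \varphi:=\sum_{k\ge1}\varphi_k .
\end{equation}
Since $|\varphi_k|\le2$ and $\PP(\varphi_k\ne0)\le M_k/N_k$, the sum is a.s.\ finite and
\[
\EE|\Phi_n|\le\sum_k\min(M_k,2nM_k/N_k)\le Cn^\gamma .
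\]

\subsection*{Complexity of the scenery}
The relative complexity of \cite{Aa} counts sceneries up to small Hamming errors when the walk is given. A splitting need not respect the walk, so we need a count which does not use it. We show that, given a slightly corrupted record of what the walker sees, the $r$ letters of scenery next to the walker lie in a list of at most $e^{\delta r}$ words.

That the scenery survives such corruption is the theme of \cite{Ka} and \cite{Au1}, where it is shown by multiscale arguments. We obtain it from the ergodic theorem for a time change which moves the walker a fixed distance to the right.

\subsection*{Organization of the paper}
The results are stated in Section 1. Section 2 contains the bound on the lists. We apply it to splittings in Section 3 and to Pinsker's conjecture in Section 4. These last two sections are independent of each other.

\section{Results}

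\begin{theorem}[Splitting theorem]\label{t1}
Let $X$ be the direct product of $k\ge1$ RWRSs with the same admissible jump distribution. If $X\cong A_1\times\dots\times A_q$, then at most $k$ of the systems $A_l$ are not Bernoulli.

In particular, if a RWRS is isomorphic to $A\times B$, then exactly one of $A$ and $B$ is Bernoulli.
\end{theorem}

\begin{corollary}[Direct factors]\label{c2}
\textup{(a)} For each $0<h\le\log2$, the $[T,T^{-1}]$ transformation has, up to isomorphism, exactly one non-Bernoulli direct factor of entropy $h$.

\textup{(b)} The number $k$ in Theorem \ref{t1} is an isomorphism invariant of $X$.
\end{corollary}

\begin{theorem}[Drift theorem]\label{t3}
Let $(Z,R)$ be aperiodic and ergodic with zero entropy, let the jumps be simple and let $\varphi$ be a tent drift of exponent $\gamma$. Then $T_\varphi$ is ergodic and its Pinsker factor is $Z$.

\textup{(a)} If $\gamma>\frac12$, then $T_\varphi$ is not a factor of any split system. Indeed, there is $L\ge1$ such that, in every joining of $T_\varphi$ with a split system, every function $\hat c$ on the split system satisfies
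\[
\PP\bigl(\hat c\ne y[0,L)\bigr)\ge1/L .
\]

\textup{(b)} If $\gamma<\frac12$, then $T_\varphi$ is isomorphic to the split system $R\times T$.
\end{theorem}

By (a), the process of words $y[0,L)$ is not even a $\overline d$-limit of processes defined on split systems. Also, $T_\varphi$ is mixing when $R$ is, since an ergodic system has Lebesgue spectrum on the orthocomplement of its Pinsker factor \cite{RS}.

\begin{corollary}[Weak form of Pinsker's conjecture]\label{c4}
Let $Z$ be ergodic with zero entropy. Every ergodic system with Pinsker factor $Z$ is a factor of a split system if and only if $Z$ is finite.
\end{corollary}

\section{Decoding the scenery}

Let $H:=2\Z$ for simple jumps and $H:=\Z$ otherwise, and let $\ab(N):=\sum_{n=1}^N1/a(n)$. The sequence $a$ is regularly varying with index less than $1$, so $\ab(N)\to\infty$. We use the following standard properties of admissible jumps; (W1) and (W4) come from the local limit theorem (see \cite{IL}).

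\smallskip
(W1) $\sup_x\PP(S_n=x)\le C/a(n)$, and $\sum_{n=1}^N\PP(S_n=0)\ge c\,\ab(N)$ for large $N$.

(W2) $\EE\omega_0=0$, and $\EE|S_n|\le Cn^\gamma$ for some $\gamma<1$.

(W3) $1-|\EE e^{is\omega_0}|\ge c\sin^2s$.

(W4) For $d\in H$, the total variation distance between the laws of $S_n$ and $S_n+d$ tends to $0$.
\smallskip

In this section $X$ is a RWRS with admissible jumps and a drift (possibly zero) such that $\EE|P_n|\le Cn^\gamma$, where $0<\gamma<1$. Set $\eta:=(1-\gamma)/4$. We write $T$ for the transformation of $X$ and of any extension of $X$.

\subsection*{Local time}
For finite $I\subset\Z$ let
\[
\ell_I(x):=\#\{t\in I:P_t=x\},\qquad \widehat\ell_I(s):=\sum_{t\in I}e^{isP_t}.
\]

\begin{lemma}\label{l1}
\textup{(i)} If $I\subset[0,n)$ depends only on $z$, then $\EE(|\widehat\ell_I(s)|^2\mid z)\le Cn/\sin^2s$.

\textup{(ii)} For $\ell=\ell_{[0,n)}$ and even $L\ge2$, $\EE\|\ell(\cdot+L)-\ell\|_1\le CLn^{1-\eta}$.
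\end{lemma}

\begin{proof}
The expectation in (i) is at most $\sum_{t,t'\in I}|\EE e^{is\omega_0}|^{|t-t'|}$, so (i) follows from (W3). By Parseval's identity and the integral of the Fej\'er kernel,
\[
\EE\|\ell(\cdot+L)-\ell\|_2^2\le Cn\int_{-\pi}^{\pi}\frac{\sin^2(Ls/2)}{\sin^2s}\,ds\le CLn .
\]
For $\rho\ge1$,
\[
\|\ell(\cdot+L)-\ell\|_1\le(2\rho+L+1)^{1/2}\|\ell(\cdot+L)-\ell\|_2+2\#\{0\le t<n:|P_t|>\rho\}.
\]
The expectation of this is at most $CL(\rho n)^{1/2}+Cn^{1+\gamma}/\rho$. Take $\rho=n^{(1+\gamma)/2}$.
\end{proof}

\subsection*{A time change}
The next lemma gives a discrete analogue of the unbiased shifts of \cite{LMT}, by a hierarchical matching as in \cite{HPPS}. Let $O$ be the dyadic odometer.

\begin{lemma}\label{l2}
For each even $L\ge2$ there is $\theta:X\times O\to\Z$ such that
\[
P_\theta=L,\qquad \PP(|\theta|\ge n)\le CLn^{-\eta},
\]
and $T^\theta$ is invertible and measure preserving on $\widetilde X\times O$ for every extension $\widetilde X$ of $X$. In particular, $\EE\log(1+|\theta|)\le C\log L$.
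\end{lemma}

\begin{proof}
A point of $O$ defines nested partitions of the time axis into intervals of length $2^j$ ($j\ge0$). Regard each time as both a sender and a receiver. At stage $j$, in each interval $J$ of the $j$th partition and for each site $x$, match as many as possible of the unmatched senders $t\in J$ with $P_t=x$ to unmatched receivers $t'\in J$ with $P_{t'}=x+L$, in increasing order. After this stage, $J$ contains exactly $\|\ell_J(\cdot+L)-\ell_J\|_1$ unmatched senders and receivers.

The rule commutes with $T$. The position of $0$ in its interval is uniform and independent of $X$. By Lemma \ref{l1}(ii), the probability that $0$ is still unmatched in either role after stage $j$ is at most $CL2^{-\eta j}$. So the matching is a.s.\ a bijection of $\Z$.

Let $\theta$ be the receiver matched to the sender $0$. The tail bound follows. The map $T^\theta$ is a bijection which is piecewise a power of $T$, so it preserves measure. The last assertion follows by summing $\min(1,CL2^{-\eta j})$ over $j$.
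\end{proof}

\begin{decoding}
For each $\delta>0$ there are $L,b\in\mathbb N$ with the following property. Let $\widetilde X$ be an extension of $X$, and let $\hat c:\widetilde X\to\mathbb A^L$ satisfy $\PP(\hat c\ne y[0,L))<1/L$. Then there are \emph{lists} $\La_r\subset\mathbb A^r$ $(r\ge1)$ such that $\La_r$ is a function of $(\hat c\circ T^t)_{|t|\le r^b}$, $\#\La_r\le e^{\delta r}$, and
\[
\PP\bigl(y[0,r)\in\La_r\text{ for all large }r\bigr)\ge1-\delta .
\]
\end{decoding}

\begin{proof}
Let $L$ be even, $\Theta:=T^\theta$ and $t_i:=\sum_{j<i}\theta\circ\Theta^j$. Then $P_{t_i}=iL$. So $\hat c\circ T^{t_i}=y[iL,(i+1)L)$, unless $\Theta^i$ sends the point into $F:=[\hat c\ne y[0,L)]$.

To each point of $\widetilde X\times O$ attach a binary message, consisting of a self-delimiting code for $\theta$, the value of $1_F$ and, only on $F$, the word $y[0,L)$. Its length $\lambda$ satisfies
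\[
\lambda\le C+C\log(1+|\theta|)+CL1_F,\qquad\text{whence}\quad\EE\lambda\le C\log L .
\]
By the ergodic theorem, $\frac1q\sum_{i<q}\lambda\circ\Theta^i$ converges a.s.\ to a limit with mean $\EE\lambda$. For $L$ large, this limit is less than $\delta L$ with probability at least $1-\delta$. On this event, for all large $r$, the first $q=\lceil r/L\rceil$ messages along the $\Theta$-orbit have total length at most $\delta r$.

These messages determine $t_0,\dots,t_{q-1}$. Together with the words $\hat c\circ T^{t_i}$, they determine $y[0,r)$. By Borel--Cantelli, $|\theta\circ\Theta^i|\le i^{2/\eta}$ for all large $i$. So with $b:=\lceil2+2/\eta\rceil$, we have $\max_{i<q}|t_i|\le r^b$ for all large $r$.

Let $\La_r$ be the set of words obtained by applying this decoding to all binary strings of length at most $\delta r$, discarding those attempts which fail or consult a time outside $[-r^b,r^b]$. For large $r$, $\#\La_r\le2^{\delta r+1}\le e^{\delta r}$. For the other $r$, take $\La_r=\varnothing$.
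\end{proof}

From now on, $\delta$ is always so small that $e^{4\delta}p_*\le1$. Thus
\begin{equation}\label{rare}\tag{$\diamondsuit$}
\PP\bigl(y[x,x+r)=u\bigr)\le e^{-4\delta r}\qquad(x\in\Z,\ u\in\mathbb A^r).
\end{equation}

\section{Splittings of RWRS}

In this section we prove Theorem \ref{t1} and Corollary \ref{c2}. There is no drift, and all RWRSs have the same admissible jump distribution.

By (W1) and the independence of the jumps, for every $d\in\Z$,
\begin{equation}\label{ltwo}\tag{$\heartsuit$}
\Bigl\|\sum_{n=1}^N1_{[S_n=d]}\Bigr\|_{L^2}+\Bigl\|\sum_{n=1}^N1_{[S_n=d]}\circ T^{-n}\Bigr\|_{L^2}\le C\,\ab(N).
\end{equation}

\subsection*{Returns are inherited}

\begin{collision}
Suppose that a RWRS with walk $S$ is a factor of a direct product of RWRSs with walks $S^1,\dots,S^q$. Then there are $j\le q$ and $d\in\Z$ such that
\[
\limsup_{N\to\infty}\frac1{\ab(N)}\sum_{n=1}^N\PP(S_n=0,\ S^j_n=d)>0 .
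\]
\end{collision}

\begin{proof}
Apply the decoding lemma with a function $\hat c$ which depends only on $\omega^j_t$ and $y^j(t)$ for $j\le q$ and $|t|<s$. This is possible for large $s$. Set $m=m(r):=r^b+s$.

We modify the lists twice. First, empty $\La_r$ unless $|S^j_t|\le m$ for all $|t|\le m$ and all $j$. By the law of large numbers, a.s.\ this changes nothing for large $r$. Now $\La_r$ depends only on the jumps at times in $[-m,m)$ and on the words $y^j[-2m,2m]$.

Second, delete from $\La_r$ every word $u$ with $\PP(u\in\La_r)\ge e^{-2\delta r}$. There are at most $e^{3\delta r}$ such words. By (\ref{rare}) and Borel--Cantelli, a.s.\ $y[0,r)$ is not among them for large $r$. Now
\begin{equation}\label{sq}
\sum_u\PP(u\in\La_r)^2\le e^{-2\delta r}\,\EE\#\La_r\le e^{-\delta r}.
\end{equation}

Choose $r_0$ so that $G:=[y[0,r)\in\La_r\ \forall r\ge r_0]$ has probability at least $1-2\delta$, and let
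\[
E_n:=G\cap T^{-n}G\cap[S_n=0].
\]
By (W1), (\ref{ltwo}) and the Cauchy--Schwarz inequality, for large $N$,
\begin{equation}\label{many}
\sum_{n=1}^N\PP(E_n)\ge(c-C\sqrt\delta)\,\ab(N).
\end{equation}
These two constants depend only on the jumps, and we take $\delta$ with $C\sqrt\delta<c$.

On $E_n$, the lists $\La_r$ and $\La_r\circ T^n$ intersect for every $r\ge r_0$. We show that this is unlikely when $\Delta_n:=\min_j|S^j_n|$ is large.

For large $d$, let $r=r(d)$ be maximal with $4m(r)<d$. Then $r\ge r_0$ and $r\ge cd^{1/b}$. Let $h_u$ be the conditional probability of $[u\in\La_r]$ given all the jumps $\omega^j_t$. It depends only on the jumps at times in $[-m,m)$. Where $\Delta_n\ge d$, the two lists read disjoint parts of each scenery, so they are conditionally independent given the jumps. Therefore, for any event $F\subset[\Delta_n\ge d]$ determined by the jumps,
\[
\PP(E_n\cap F)\le\sum_u\EE(1_F\cdot h_u\cdot h_u\circ T^n).
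\]

Suppose that $n\ge d$. Then $h_u$ and $h_u\circ T^n$ are independent, and neither involves the $n-2m\ge n/2$ jumps at times in $[m,n-m)$. Taking $F=[\Delta_n=d]$, applying (W1) to these jumps and using (\ref{sq}), we get
\[
\PP(E_n\cap[\Delta_n=d])\le\frac{C}{a(n)}e^{-\delta r(d)} .
\]
Taking $d=n$ and $F=[\Delta_n>n]$, we get $\PP(E_n\cap[\Delta_n>n])\le e^{-\delta r(n)}$ for large $n$. Since $\sum_de^{-\delta r(d)}<\infty$, it follows that for large $J$,
\[
\sum_{n=1}^N\PP(E_n\cap[\Delta_n>J])\le C\,\ab(N)\sum_{d>J}e^{-\delta r(d)}+O(1).
\]
For $J$ large enough and all large $N$, this is less than half the right side of (\ref{many}). The lemma follows, with $|d|\le J$.
\end{proof}

\begin{remark}
If the RWRS were a factor of a Bernoulli shift, the same argument would give $\sum_n\PP(E_n)<\infty$, contradicting (\ref{many}). So non-Bernoullicity is recovered for all the RWRSs considered here.
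\end{remark}

\subsection*{Each scenery lies on one side}
Let $X$ be as in Theorem \ref{t1}. Write its points as $x=(\omega,y)$, where $y=(y^1,\dots,y^k)$, and its walk as $S=(S^1,\dots,S^k)$. For $v\in\Z^k$, let $\sigma^vy:=(\sigma^{v_1}y^1,\dots,\sigma^{v_k}y^k)$. We still write $\nu$ for the law of $y$. The system $X$ and its factors are K-automorphisms, and hence mixing.

For a factor $A$ of $X$, let $\PP_A$ be the relatively independent self-joining of $X$ over $A$, with coordinates $x,x'$. We say that $A$ \emph{holds} $y^i$ if
\[
\PP_A(y^i=y'^i)>0 .
\]
With $f_{r,u}:=1_{[y^i[-r,r]=u]}$, we have
\begin{equation}\label{holds}
\PP_A(y^i=y'^i)=\lim_{r\to\infty}\sum_u\|\EE(f_{r,u}\mid A)\|_{L^2}^2 .
\end{equation}
So if $A$ holds $y^i$, then so does every factor containing $A$.

\begin{lemma}\label{l3}
Let $X=A\times B$. Suppose that for some $i,j$ and $d$,
\[
\limsup_{N\to\infty}\frac1{\ab(N)}\sum_{n=1}^N\PP_A(S^i_n=0,\ S'^j_n=d)=:c_0>0 .
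\]
Then $A$ holds $y^i$.
\end{lemma}

\begin{proof}
Let $\pi_n:=\PP(S^j_n=d\mid A)$ and, for bounded functions $f,g$ on $X$, let
\[
\Gamma_N(f,g):=\frac1{\ab(N)}\sum_{n=1}^N\EE(\pi_n\cdot f\cdot g\circ T^n).
\]
By (\ref{ltwo}) and Jensen's inequality,
\begin{equation}\label{cont}
|\Gamma_N(f,g)|\le C\min\bigl(\|f\|_{L^2}\|g\|_\infty,\ \|f\|_\infty\|g\|_{L^2}\bigr).
\end{equation}
We claim that
\begin{equation}\label{mix}
\Gamma_N(f,g)-\Gamma_N\bigl(\EE(f\mid A),\EE(g\mid A)\bigr)\longrightarrow0\qquad(N\to\infty).
\end{equation}
Suppose that $f$ and $g$ are each the product of a bounded function on $A$ and a bounded function on $B$. Since $B$ is mixing, the $n$th term of the difference is $o(\EE\pi_n)=o(1/a(n))$, which gives (\ref{mix}). The general case follows from (\ref{cont}), on approximating first $f$ and then $g$ in $L^2$ by finite sums of such products.

If $S^i_n=0$, then $\sum_uf_{r,u}\cdot f_{r,u}\circ T^n=1$. Set $\mu_r:=\max_u\EE(f_{r,u}\mid A)$. By (\ref{mix}) and (\ref{cont}),
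\[
c_0\le\limsup_N\sum_u\Gamma_N(f_{r,u},f_{r,u})\le\limsup_N\Gamma_N(\mu_r,1)\le C\|\mu_r\|_{L^2}.
\]
So the sum in (\ref{holds}) is at least $(c_0/C)^2$ for every $r$.
\end{proof}

\subsection*{The other side is Bernoulli}
We use \emph{almost block independence} \cite{Sh}. A finite-valued ergodic process is Bernoulli if, for each $\e>0$ and all large $n$, it is within $\overline d$-distance $\e$ of the concatenation of independent copies of its $n$-block.

\begin{lemma}\label{l4}
If $X=A\times B$ and $A$ holds each of $y^1,\dots,y^k$, then $B$ is Bernoulli.
\end{lemma}

\begin{proof}
We work with $\PP_A$, so that $x=(a,b)$ and $x'=(a,b')$ with $a,b,b'$ independent. This joining is ergodic. The event that $y'^i=\sigma^dy^i$ for some $d\in H$ has positive probability. It is invariant, because differences of jumps lie in $H$. So there is an $H^k$-valued random variable $D$ with
\[
y'=\sigma^Dy\qquad\text{a.s.}
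\]
Thus $x'$ describes a walk $D+S'_t$ in the scenery $y$, while $b'$ is independent of $y$. Fix $\e>0$.

(1) \emph{For large $K$, the laws of $(y,(D+S'_t)_{t\ge K})$ and $(y,(S_t)_{t\ge K})$ are within $\e$ in total variation.}

The variable $D$ is a function of the independent variables $b,y',\omega'$. So for some $K_0$, it agrees off a set of measure $\e/3$ with an $H^k$-valued variable $D^\circ$ which is measurable with respect to $\mathcal F:=\sigma(b,y',\omega'_t:t<K_0)$. The scenery $y^\circ:=\sigma^{-D^\circ}y'$ is $\mathcal F$-measurable, and its law is within $\e/3$ of $\nu$.

Given $\mathcal F$, the process $(D^\circ+S'_t)_{t\ge K_0}$ is a random walk. Its starting point is congruent modulo $H^k$ to each possible value of $S_{K_0}$. By (W4), for large $K$ its conditional law from time $K$ on is, on average, within $\e/3$ of the law of $(S_t)_{t\ge K}$. Adding the three errors proves (1).

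By maximal coupling conditionally on $y$, an enlargement of the space carries a two-sided walk $S^*$, distributed as $S$ and independent of $y$, with
\[
\PP(S^*_t=D+S'_t\ \ \forall t\ge K)\ge1-\e .
\]

(2) \emph{Every finite-valued, $B$-measurable function $f$ generates an almost block independent process.}

Choose $f^\circ$, depending only on $y$ and $(\omega_t)_{|t|<s}$, with $\PP(f\ne f^\circ)<\e$. Let $F_t:=f(T^tx')$, and let $x^*$ be the point of $X$ with scenery $y$ and walk $S^*$. For $t\ge K+s$,
\begin{equation}\label{agree}
\PP\bigl(F_t\ne f^\circ(T^tx^*)\bigr)\le2\e .
\end{equation}

Let $Q_y$ be the conditional law, given $y$, of the pair $\bigl((S^*_t)_{0\le t\le n},(F_t)_{0\le t<n}\bigr)$. Both $S^*$ and $b'$ are independent of $y$. So for a.e.\ $y$, the first marginal of $Q_y$ is the law of $n$ steps of the walk, and the second is the law of the $n$-block of the $f$-process.

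Now sample $y$ from $\nu$ and proceed in rounds. In each round, with the walker at the site $v$, sample a path and a word afresh from $Q_{\sigma^vy}$. Move the walker along the path and append the word to an output sequence.

Given $y$ and all earlier rounds, the path and the word each have their fixed law. So the paths combine to form a random walk independent of $y$. After adding independent jumps at negative times, we have a point $\tilde x$ with the law of $X$. For the same reason, the output is a concatenation of independent $n$-blocks of the $f$-process.

The scenery seen at the start of each round has law $\nu$, so (\ref{agree}) applies in every round at the times $K+s\le t\le n-s$. Hence the expected proportion of disagreements between the output and $(f(T^t\tilde x))_{t\ge0}$ is at most $3\e+(K+2s)/n$. This proves (2).

An increasing union of Bernoulli factors is Bernoulli \cite{O3}, so $B$ is Bernoulli.
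\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
Let $x^{(1)},\dots,x^{(q)}$ be independent copies of $X=A_1\times\dots\times A_q$. Let $x$ be the point whose $A_l$-coordinate is that of $x^{(l)}$, for each $l$. This exhibits $X$ as a factor of a product of $qk$ RWRSs, and the pair $(x,x^{(l)})$ has law $\PP_{A_l}$.

Fix $i\le k$ and apply the collision lemma to the $i$th walk of $x$. It gives $l,j,d$ for which the hypothesis of Lemma \ref{l3} holds with $A=A_l$. So there is $l(i)$ such that $A_{l(i)}$ holds $y^i$.

If $l\notin\{l(1),\dots,l(k)\}$, then $\prod_{l'\ne l}A_{l'}$ holds every scenery, and $A_l$ is Bernoulli by Lemma \ref{l4}. The last assertion follows because a RWRS is not Bernoulli.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c2}]
(a) The entropy of $[T,T^{-1}]$ is $\log2$. By \cite{Au2} and Ornstein's isomorphism theorem, it splits as $A\times B$ with $B$ Bernoulli and $h(A)=h$. Then $A$ is not Bernoulli.

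Let $A'\times B'$ be another splitting, with $A'$ non-Bernoulli of entropy $h$. By Theorem \ref{t1}, $B'$ is Bernoulli, so $B'\cong B$. Thouvenot \cite{Th} proved that a Bernoulli factor can be cancelled from an isomorphism $A\times B\cong A'\times B$ when $A,A'$ have finite entropy and the weak Pinsker property. So $A\cong A'$.

(b) By Theorem \ref{t1}, $k$ is the largest number of non-Bernoulli factors in a splitting of $X$.
\end{proof}

\section{RWRS with drift}

In this section we prove Theorem \ref{t3} and Corollary \ref{c4}. The jumps are simple and $\varphi$ is given by (\ref{drift}).

\subsection*{The Pinsker factor}
We adapt the argument of \cite{Me}. Let $\mathcal A:=\sigma(z,y,\omega_t:t\ge0)$. The $\sigma$-algebras $\mathcal A_n:=T_\varphi^{-n}\mathcal A$ $(n\in\Z)$ decrease and together generate. By \cite{RS}, the Pinsker factor is contained in $\bigcap_n\mathcal A_n$.

Consider a bounded function $F=F_1(z)F_2(\omega_0,\dots,\omega_{j-1})F_3(y)$. The $\sigma$-algebra $\mathcal A_n$ is generated by $z$, $\sigma^{P_n}y$ and $(\omega_t)_{t\ge n}$, and is independent of $\omega_0,\dots,\omega_{n-1}$. If $F_3=1$, then $\EE(F\mid\mathcal A_n)=F_1\EE F_2$ for $n\ge j$. If $\EE F_3=0$, then the spectral measure $\varsigma$ of $F_3$ under $\sigma$ is continuous, and
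\[
\|\EE(F\mid\mathcal A_n)\|_{L^2}^2\le\|F_1\|_\infty^2\|F_2\|_\infty^2\int|\cos s|^{2(n-j)}\,d\varsigma(s)\longrightarrow0 .
\]
So $\bigcap_n\mathcal A_n=Z$. As $Z$ has zero entropy, it is the Pinsker factor. Invariant sets belong to the Pinsker factor, so $T_\varphi$ is ergodic.

\subsection*{Superdiffusive drift}
The idea of the proof of (a) is as follows. A tent makes the walker retrace its route, so the record is roughly a palindrome about centres chosen by $z$. A process independent of $z$ would have to be prepared for all centres at once. This is ruled out by the following lemma of Montanari \cite{Mo} and Raghavendra and Tan \cite{RT}. Here $I$ denotes mutual information.

\begin{pinning}
Let $V_0,\dots,V_{n-1}$ each take at most $e^D$ values, and let $\kappa\in\mathbb N$. There is $E\subset[0,n)$ with $\#E<\kappa$ such that, with $V_E:=(V_t)_{t\in E}$,
\[
\sum_{0\le t,t'<n}I(V_t;V_{t'}\mid V_E)\le n^2D/\kappa .
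\]
\end{pinning}

\begin{proof}
By the chain rule, $\sum_{i=1}^\kappa I(V_t;V_{t_i}\mid V_{t_1},\dots,V_{t_{i-1}})\le D$. Average over $t,t_1,\dots,t_\kappa$, and then fix suitable $i$ and $t_1,\dots,t_{i-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}\textup{(a)}]
Fix $\delta\le1/100$ satisfying (\ref{rare}), and take $L,b$ from the decoding lemma. Consider a joining of $T_\varphi$ with $Z'\times W$, where $Z'$ has zero entropy and $W$ is a K-automorphism. Denote its transformation by $T$. Replacing $Z'$ by $Z'\vee Z$, we may assume that $Z'\supset Z$. Then:

$\bullet$ $W$ is independent of $Z'$, since K-automorphisms are disjoint from zero entropy systems \cite{Pi};

$\bullet$ $y$ is independent of $Z'$, since in any joining a zero entropy system is relatively independent of a given system over the latter's Pinsker factor \cite{GTW}.

Suppose that $\PP(\hat c\ne y[0,L))<1/L$ for some $\hat c$ on $Z'\times W$. By approximation, we may assume that $\hat c$ is a function of $z'\in Z'$ and of a finite-valued function $v$ on $W$.

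\smallskip
\emph{Parameters.} Let $N=N_k$, $M=M_k$, $w=w_k$, $p=p_k$ and $\beta:=\gamma-\frac12$. All limits are as $k\to\infty$. Set
\[
n:=\lfloor N^{1+3\beta/2}\rfloor,\quad r:=\lceil\log^2N\rceil,\quad\kappa:=\lceil\sqrt n\,N^{\beta/16}\rceil,\quad\rho:=\frac{2\sqrt n\log N}{M}.
\]
Then $n\le N^2$ and $\rho=N^{-\beta/4+o(1)}$.

Let $Z_N$ consist of the points $z$ of the $k$th tower below level $N^4-N^2$ such that $\varphi_j(R^tz)=0$ for all $j>k$ and $0\le t<N^2$. Then $\PP(Z_N)\to1$, and $\PP(Z_N\cap[p=i])\le1/N$ for each $i$. On $Z_N$, for large $k$,
\begin{equation}\label{tent}
|\Phi_t-w(p+t)+w(p)|\le\sum_{j<k}M_j\le\sqrt N\qquad(0\le t\le n).
\end{equation}

All times below lie in $[0,n)$. Call $t$ \emph{tame} if $|S_t|\le\sqrt n\log N$. The expected number of other times is $o(n)$. Call $t,t'$ \emph{close} if
\[
\bigl|\,\|(p+t)/N\|-\|(p+t')/N\|\,\bigr|\le\rho .
\]
By (\ref{tent}), on $Z_N$ every tame time has $|P_t|\le2M\le N$, and two tame times with $P_t=P_{t'}$ are close.

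Write $U(x):=y[x,x+r)$ and $\La(t):=\La_r\circ T^t$. By the decoding lemma,
\begin{equation}\label{inlist}
\PP\bigl(U(P_t)\notin\La(t)\bigr)\le\delta+o(1).
\end{equation}
The list $\La(t)$ is a function of $z'$ and $V_t:=(v\circ T^j)_{|j-t|\le r^b}$. The variable $V_t$ takes at most $e^D$ values, where $1\le D=N^{o(1)}$. Take $E$ from the pinning lemma.

Call a word $u$ \emph{popular} if $\PP(u\in\La(t)\mid Z',V_E)\ge e^{-2\delta r}$ for some $t$. The set of popular words is a function of $(z',V_E)$ and has at most $ne^{3\delta r}$ elements.

\smallskip
(1) \emph{With probability tending to $1$, there are $o(n)$ tame times $t$ with $U(P_t)$ popular.}

Let $g:=\lceil\kappa D\rceil$. If $U(x)$ is popular for $rg$ sites $x\in[-N,N]$, then $g$ of these sites are congruent modulo $r$, so their words occupy disjoint intervals. Given $z'$, the scenery has law $\nu$, and there are at most $e^{\kappa D}$ possibilities for the set of popular words. By (\ref{rare}) and a union bound, the probability of having $rg$ such sites is at most
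\[
e^{\kappa D}\bigl((2N+1)\,n\,e^{-\delta r}\bigr)^g\longrightarrow0 .
\]

Let $Q$ be the number of ordered pairs of tame times with $P_t=P_{t'}$. Each $t$ is close to at most $C\rho n$ times $t'$, and $\PP(P_t=P_{t'}\mid z)\le C(1+|t-t'|)^{-1/2}$. Hence
\[
\EE(1_{Z_N}Q)\le Cn(\rho n)^{1/2}=n^{3/2}N^{-\beta/8+o(1)} .
\]
By the Cauchy--Schwarz inequality, at most $(rgQ)^{1/2}$ tame times are spent in any set of $rg$ sites. With probability tending to $1$, this is at most $nN^{-\beta/32+o(1)}$. This proves (1).

\smallskip
Next we compare the outward and return journeys. Let $i(t)\in[0,N)$ be the residue of $p+t$ modulo $N$, and set
\[
I^+:=\{N\le t<n:0<i(t)<N/2\},\quad t^*:=t-2i(t),\quad I^-:=\{t^*:t\in I^+\}.
\]
The map $t\mapsto t^*$ is injective on $I^+$, and $i(t^*)=N-i(t)$. The sets $I^\pm$ are disjoint, depend only on $z$ and have at least $n/3$ elements each for large $k$. Let $\ell^\pm:=\ell_{I^\pm}$.

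\smallskip
(2) $\EE\bigl(1_{Z_N}\|\ell^+-\ell^-\|_2^2\bigr)=o(n^2/M)$.

The difference $P_t-P_{t^*}$ is even, so $|e^{isP_t}-e^{isP_{t^*}}|\le|P_t-P_{t^*}|\,|\sin s|$. Since $w$ is even and $t-t^*<N$, (\ref{tent}) gives $\EE(1_{Z_N}|P_t-P_{t^*}|^2)\le CN$. Together with Lemma \ref{l1}(i), this yields
\[
\EE\bigl(1_{Z_N}|\widehat\ell^+(s)-\widehat\ell^-(s)|^2\bigr)\le C\min\Bigl(\frac n{\sin^2s},\ n^2N\sin^2s\Bigr).
\]
The integral of the right side over $[-\pi,\pi]$ is at most $Cn^{5/4}N^{1/4}\le CN^{-\beta/8}n^2/M$. This proves (2).

\smallskip
Let $\mathcal M_{t,t'}$ be the event that $z\in Z_N$, $t\in I^+$, $t'\in I^-$ and $t,t'$ are close. Let $\mathcal C_{t,t'}$ be the event that $\La(t)\cap\La(t')$ contains a word which is not popular. Set
\[
\Sigma:=\sum_{t,t'}\PP(\mathcal M_{t,t'}\cap\mathcal C_{t,t'}).
\]

\smallskip
(3) $\Sigma\ge cn^2/M$.

Call $t$ \emph{good} if it is tame, $U(P_t)\in\La(t)$ and $U(P_t)$ is not popular. Let $g^\pm\le\ell^\pm$ be the local times of the good times in $I^\pm$. On $Z_N$ they are supported in $[-2M,2M]$, so
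\[
\sum_x\min\bigl(g^+(x),g^-(x)\bigr)\ge\#I^+-\#\{t\text{ not good}\}-(4M+1)^{1/2}\|\ell^+-\ell^-\|_2 .
\]
By (\ref{inlist}), Markov's inequality and (1), with probability at least $\frac12$ there are at most $n/40+o(n)$ times which are not good. By (2), with probability at least $\frac13$ we have $z\in Z_N$ and the right side above is at least $n/4$. In that case
\[
\sum_xg^+(x)g^-(x)\ge\frac{(n/4)^2}{4M+1}.
\]
The left side counts the pairs of good times $(t,t')\in I^+\times I^-$ with $P_t=P_{t'}$. For each of these, $\mathcal M_{t,t'}\cap\mathcal C_{t,t'}$ occurs. This proves (3).

\smallskip
(4) $\Sigma=o(n^2/M)$.

On $\mathcal M_{t,t'}$ we have $\|(2p+t+t')/N\|\le\rho$. This allows at most $C\rho N$ values of $p$, so $\PP(\mathcal M_{t,t'})\le C\rho$.

Now condition on $z'$ and $V_E$. If $V_t$ and $V_{t'}$ were independent, with their actual conditional marginals, then $\mathcal C_{t,t'}$ would have conditional probability at most $e^{\delta r}e^{-2\delta r}$. For probabilities $m,m'$ and an event $F$, the variational formula for relative entropy, applied to $1_F$, gives
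\[
m(F)\le D_{\mathrm{KL}}(m\|m')+2m'(F).
\]
Since $W$ is independent of $Z'$, the joint law of the $V_t$ does not depend on $z'$. Averaging over $V_E$, we obtain
\[
\PP(\mathcal C_{t,t'}\mid Z')\le I(V_t;V_{t'}\mid V_E)+2e^{-\delta r}.
\]
The event $\mathcal M_{t,t'}$ is $Z'$-measurable. So by the pinning lemma,
\[
\Sigma\le C\rho n^2\bigl(D/\kappa+2e^{-\delta r}\bigr)\le N^{-\beta/16+o(1)}\,n^2/M .
\]
This proves (4), which contradicts (3).
\end{proof}

\subsection*{Subdiffusive drift}
When $\gamma<\frac12$, the tents can be hidden in the fluctuations of the walk.

\begin{proof}[Proof of Theorem \ref{t3}\textup{(b)}]
Fix $k$, and let $N=N_k$, $M=M_k$ and $l:=\lfloor\sqrt N\rfloor$. The difference $w_k(i+1)-w_k(i)$ is nonzero at $M-1$ points $i_1<\dots<i_{M-1}$ of $[0,N)$, with $|i_j-jN/M|\le1$. Its values $d_j=\pm2$ there have sum $0$. Since $N_1$ is large, the \emph{windows} $[i_j,i_j+l)$ are disjoint subsets of $[0,N)$.

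For a configuration of jumps in the windows, let $\mathbf s\in\Z^{M-1}$ be the vector of window sums, and let $\mathbf d:=(d_j)$. With $b_j:=2^{-l}\binom lj$,
\[
\sum_j\bigl(\sqrt{b_{j+1}}-\sqrt{b_j}\bigr)^2\le\sum_j(b_j+b_{j+1})\Bigl(\frac{l-2j-1}{l+1}\Bigr)^2\le\frac Cl .
\]
Squared Hellinger distance is subadditive over products. So the laws of $\mathbf s$ and $\mathbf s+\mathbf d$ are within $\e_k:=C(M/l)^{1/2}$ in total variation. Note that $\e_k=O(N^{(\gamma-1/2)/2})$.

All configurations are equally likely. Hence there is an injection, defined on all but a proportion $\e_k$ of them, which adds $\mathbf d$ to $\mathbf s$. It preserves the total sum of the jumps, and we extend it to a permutation which also does so.

A \emph{block} is a time interval $[t,t+N)$ such that $R^tz$ lies in a level of the $k$th tower divisible by $N$. Applying the permutation in every block defines an automorphism $\Theta_k$ of $Z\times\Omega$ which fixes $z$ and commutes with $\overline R:=R\times\tau$.

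Let $\xi(z,\omega):=\omega_0$. The function $\varphi_k+\xi-\xi\circ\Theta_k$ vanishes outside the blocks and sums to zero over each block. So it equals $u_k\circ\overline R-u_k$, where $u_k$ is its sum from the start of the current block up to time $-1$ (and $u_k=0$ outside the blocks). If time $0$ is not in a window, then $\xi\circ\Theta_k=\xi$. If moreover the injection is defined in the current block, then $u_k=0$. The windows have density at most $Ml/N\le C\e_k$, so
\[
\PP(u_k\ne0)+\PP(\xi\circ\Theta_k\ne\xi)\le C\e_k .
\]

Let $\Theta^{(k)}:=\Theta_k\circ\dots\circ\Theta_1$. By Borel--Cantelli, $\Theta^{(k)}$ converges a.s., coordinatewise, to a measure preserving map $\Theta$ commuting with $\overline R$. The sum $u:=\sum_ku_k\circ\Theta^{(k-1)}$ is a.s.\ finite, and
\[
\varphi+\xi-\xi\circ\Theta=u\circ\overline R-u .
\]

The jump $\omega_0$ is determined by $z$ and the jumps of $\Theta^{(k)}(z,\omega)$ at times $|t|\le2N_k$. These agree with the jumps of $\Theta(z,\omega)$ off a set of measure $CN_k\sum_{j>k}\e_j$, which tends to $0$. So $\Theta$ is invertible. The map
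\[
(z,\omega,y)\mapsto\bigl(\Theta(z,\omega),\sigma^{-u(z,\omega)}y\bigr)
\]
is an isomorphism from $T_\varphi$ to $R\times T$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c4}]
If $Z$ is not finite, it is aperiodic and Theorem \ref{t3}(a) applies.

For the converse we use co-induction, as is done for two points in \cite{GW}. Let the Pinsker factor of $(X,T)$ be finite, with atoms $X_i=T^iX_0$ $(i\in\Z/d\Z)$. Then $T^d$ is a K-automorphism on each $X_i$. On $W:=\prod_iX_i$, the transformation $(x_i)_i\mapsto(Tx_{i-1})_i$ is a K-automorphism, because its $d$th power is. The map $(j,(x_i)_i)\mapsto x_j$ is a factor map from $(\Z/d\Z)\times W$ onto $X$.
\end{proof}

\section*{Concluding remarks and questions}

The proof of Theorem \ref{t1} assigns each scenery to one side of a splitting. Is each side isomorphic, modulo Bernoulli shifts, to the product of the RWRSs assigned to it? This would be a unique factorization theorem. We have proved it only when one side holds all the sceneries.

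The decoding lemma needs $\EE\log(1+|\theta|)<\infty$. Our bound for this does not cover $1$-stable walks or walks on $\Z^2$, and we do not know whether Theorem \ref{t1} holds for them.

Theorem \ref{t3} leaves open the exponent $\gamma=\frac12$. We also do not know whether the systems in Theorem \ref{t3}(a) can be factors of compact extensions of split systems.

\end{document}
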